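\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
  \newtheorem{Thm}{Theorem}[section]
  \newtheorem{Lma}[Thm]{Lemma}
  \newtheorem{Cor}[Thm]{Corollary}
  \newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
  \newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
  \newtheorem{Rem}[Thm]{Remark}
  \newtheorem{Que}[Thm]{Question}

\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Spec}{\operatorname{Spec}}
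\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cx}{\operatorname{cx}}
\renewcommand{\ge}{\geqslant} \renewcommand{\le}{\leqslant}

\begin{document}

\title[Symbolic analytic spread and Frobenius complexity]
{\bf The symbolic analytic spread\\ and the Frobenius complexity can be infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every characteristic, the numbers of generators of the
symbolic powers of a prime ideal in a complete regular local ring can
exceed any given function infinitely often. We also construct complete
normal local domains of infinite Frobenius complexity.
\end{abstract}
\maketitle

\section{Introduction and terminology}

Apart from the rings of Frobenius operators, all rings in this paper are
commutative and Noetherian. For a finitely generated module $M$ over a
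local ring $(R,\fm,k)$, we write $\mu(M)$ or $\mu_R(M)$ for its least
number of generators. The $n^{th}$ symbolic power of a prime ideal $P$ is
$P^{(n)}=P^nR_P\cap R$. No restriction is placed on the characteristic
unless we say so. In characteristic $p>0$, the letter $q$ stands for $p^e$.

The function $n\mapsto\mu(P^n)$ is eventually a polynomial, because the
Rees algebra of $P$ is Noetherian. The symbolic Rees algebra need not be
Noetherian, and it has been an open problem whether $\mu(P^{(n)})$ is at
least bounded by a polynomial. Such bounds were obtained under additional
hypotheses by Dutta~\cite{Du} and by Dao and Monta\~no~\cite{DM}. Hochster
and Chen~\cite{HC} treat further cases by means of prime filtrations. In
the negative direction, it was recently shown in~\cite{Reg} that the
regularity of the symbolic powers of a homogeneous ideal need not have a
linear bound.

A parallel problem concerns the ring of Frobenius operators on the
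injective hull of the residue field. Enescu and Yao~\cite{EY2} measured the
growth of the generators of this ring by an invariant called the Frobenius
complexity. It is finite for standard graded algebras over an F-finite
field, localized at the homogeneous maximal ideal, by Enescu and
P\'erez~\cite{EP}, and in the cases covered by~\cite{DM}. Its finiteness in
general has remained open.

We show that both problems have a negative answer, and that no function can
take the place of the polynomial. Let $\varphi:\NN\to\NN$ be arbitrary. Our
main result, Theorem~\ref{regular}, gives over any field $k$ a prime ideal
$P$ in a power series ring $k[[x_1,\dotsc,x_N]]$ such that
$$\mu(P^{(n)})\ge\varphi(n)\quad\text{for infinitely many } n.$$
It gives such primes in regular local rings of mixed characteristic as
well. Theorem~\ref{normal} is the analogous statement for Frobenius
operators over complete normal domains of dimension seven, in every prime
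characteristic.

Here are the precise definitions of the two invariants. Suppose that
$(R,\fm,k)$ is complete of characteristic $p$, and let $E$ be the injective
hull of $k$. Let $\cF^e(E)$ be the left $R$-module of additive maps
$\theta:E\to E$ with $\theta(ru)=r^q\theta(u)$ for $r\in R$ and $u\in E$.
Composition makes $\bigoplus_{e\ge0}\cF^e(E)$ a graded ring whose degree
zero part is $R$.

\begin{Def}
Let $(R,\fm,k)$ be a local ring.
\begin{enumerate}
\item The \emph{symbolic analytic spread} of a prime ideal $P$ is
(see~\cite{DM})
$$s\ell(P):=\inf\{t\in\mathbb R:\mu(P^{(n)})=O(n^{t-1})\}.$$
\item If $R$ is complete of characteristic $p$, put
$$c_e(R):=\mu\Big(\cF^e(E)\Big/\sum_{0<i<e}\cF^i(E)\circ\cF^{e-i}(E)\Big)
\quad\text{for } e\ge1.$$
The \emph{Frobenius complexity} of $R$ is (see~\cite{EY2})
$$\cx_F(R):=\inf\{t\in\mathbb R:c_e(R)=O(p^{et})\}.$$
\end{enumerate}
In both cases the infimum of the empty set is $\infty$.
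\end{Def}

One step in our treatment of symbolic powers parallels part of the method by which Enescu and Yao
proved the semicontinuity of the Frobenius splitting numbers
\cite[Lemma~3.3 and Theorem~3.4]{EY}. To pass from an ideal $I$ to an ideal
$I+(\boldsymbol x)$, they filter the modules attached to $I$ so that, after
a flat base change, $\boldsymbol x$ is regular on every factor. Lengths for
the larger ideal can then be computed one factor at a time. We use a similar filtration with
$I$ the ideal of a projective scheme and $\boldsymbol x$ a generic
hypersurface section, and we compute cohomology in place of length. The
outcome, Theorem~\ref{transfer}, is that the sections of the powers of any
nef line bundle, on any projective scheme over a local domain, are quotients
of graded pieces of the symbolic powers of one prime ideal.

Several ideas are borrowed. Blowing up a divisor on a subvariety, so
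as to prescribe a line bundle on that subvariety, goes back to
Zariski~\cite{Z}. Sannai and Tanaka~\cite{ST} used it to turn a nef line
bundle into a non-Noetherian symbolic Rees algebra, and theirs is the
construction closest to Section~\ref{sec-proj}. Expressing a substitution
through equations with separated variables is a device of Becker~\cite{B}.
Special line bundles on a curve of genus two in characteristic $p$ were used
by Cutkosky and Srinivas~\cite{CS} to produce irregular dimensions of linear
systems. The fast growth itself comes from lacunary series, as in
Liouville's construction of transcendental numbers.

\section{The questions}

The two problems can be stated as follows; see \cite{DM} for the first and
\cite{EY2, EP, DM} for the second.

\begin{Que}\label{q1}
Is $s\ell(P)<\infty$ for every prime ideal $P$ of a local ring? Is this so
at least when the ring is regular?
\end{Que}

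\begin{Que}\label{q2}
Is $\cx_F(R)<\infty$ for every complete local ring $R$ of prime
characteristic? Is this so at least when $R$ is normal?
\end{Que}

Our examples are completions of graded rings over a local base. By the next
lemma, it is enough to find a single graded piece of moderate degree that
needs many generators over the base.

\begin{Lma}\label{count}
Let $G$ be an $\NN$-graded ring, generated by $N$ homogeneous elements of
positive degree over a local ring $G_0=(A,\fm,k)$. Let $M$ be a finitely
generated $\NN$-graded $G$-module. Then, for all $j\ge0$,
$$\mu_A(M_j)\le(j+1)^N\dim_k(M\otimes_Gk).$$
\end{Lma}

\begin{proof}
By the graded form of Nakayama's lemma, $M$ is generated by
$\dim_k(M\otimes_Gk)$ homogeneous elements. The $A$-module $M_j$ is spanned
by products of these with monomials in the $N$ algebra generators in which
every exponent is at most $j$.
\end{proof}

In both constructions the many generators come from the following ideals.

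\begin{Lma}\label{quadric}
Let $A$ be a regular local ring of dimension four with regular system of
parameters $x,y,z,w$, and let $B=A/(xw-yz)$. Then, for every $h\ge1$, the
ideal $(x^hB:_By^h)$ needs at least $h+1$ generators.
\end{Lma}

\begin{proof}
Call this ideal $\fa$, and let $\fn$ and $k$ be the maximal ideal and the
residue field of $B$. The ring $\gr_\fn(B)=k[x,y,z,w]/(xw-yz)$ embeds in
$k[s_1,s_2,t_1,t_2]$ by
$$x\mapsto s_1t_1,\quad y\mapsto s_1t_2,\quad z\mapsto s_2t_1,\quad
w\mapsto s_2t_2.$$
It is a domain, so taking initial forms is multiplicative. If $cy^h=ax^h$
with $c\ne0$, the initial forms satisfy $c^*t_2^h=a^*t_1^h$. Thus $t_1^h$
divides $c^*$, and $c\in\fn^h$. Hence $\fa\subseteq\fn^h$, and we have a map
$\fa/\fn\fa\to\fn^h/\fn^{h+1}$.

For $0\le i\le h$ we have $x^iz^{h-i}y^h=x^hy^iw^{h-i}$ in $B$, so
$x^iz^{h-i}\in\fa$. These $h+1$ elements are linearly independent in
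$\fn^h/\fn^{h+1}$.
\end{proof}

A line bundle on a projective scheme over a local ring $A$ is \emph{nef} if
it has nonnegative degree on every integral curve in the closed fiber.
Nonnegative powers of nef line bundles are nef, and so are their pullbacks
along morphisms of projective $A$-schemes. We will use Fujita's vanishing
theorem in the relative form due to Keeler \cite[Theorem~1.5]{Ke}.

\begin{Thm}\label{fujita}
Let $A$ be a local ring and $Z$ a closed subscheme of $\PP^r_A$. There is an
integer $d_1$ such that $H^i(Z,L(d))=0$ for all $i>0$, all $d\ge d_1$ and
all nef line bundles $L$ on $Z$.
\end{Thm}

\section{Projective schemes over a local ring}\label{sec-proj}

In this section $A$ is a local ring, and products of schemes are taken over
$A$. We begin with a counterpart of \cite[Lemma~3.3]{EY} for ordinary
powers.

\begin{Lma}\label{filtration}
Let $I$ be an ideal of a ring $S$, let $t\in S$ be a nonzerodivisor on
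$I^j/I^{j+1}$ for every $j\ge0$, and put $J=I+(t)$. Consider the filtration
$$J^n\supseteq IJ^{n-1}\supseteq\cdots\supseteq I^{n-1}J\supseteq I^n.$$
For $0\le j<n$, the natural map
$I^jJ^{n-j}/I^{j+1}J^{n-j-1}\to I^j/I^{j+1}$ is injective, with image
$t^{n-j}(I^j/I^{j+1})$.
\end{Lma}

\begin{proof}
We have $I^jJ^{n-j}=t^{n-j}I^j+I^{j+1}J^{n-j-1}$, which identifies the
image. If $a\in I^j$ and $t^{n-j}a\in I^{j+1}$, then $a\in I^{j+1}$ by
hypothesis, and so $t^{n-j}a\in I^{j+1}J^{n-j-1}$.
\end{proof}

The next lemma controls the cohomology of all the factors at once.

\begin{Lma}\label{vanishing}
Let $Y\subseteq\PP^r_A$ be a closed subscheme with ideal sheaf $\cI$. For
all sufficiently large $d$ we have
$$H^1\big(Y,(\cI^j/\cI^{j+1})(dj)\otimes L\big)=0\quad\text{and}\quad
H^1\big(\PP^r_A,\cI^j(dj)\big)=0$$
for every $j\ge1$ and every nef line bundle $L$ on $Y$.
\end{Lma}

\begin{proof}
Let $Z\subseteq\PP^r_A$ be a closed subscheme, and let
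$\cG=\bigoplus_j\cG_j$ be a quasi-coherent graded module of finite type
over a standard graded polynomial algebra $\cO_Z[u_1,\dotsc,u_b]$. We claim
that there is $d_0\ge0$ such that
\[
H^1(Z,\cG_j(d')\otimes L)=0\quad\text{for all $j$, all $d'\ge d_0$ and all
nef $L$ on $Z$.}\tag{$*$}
\]
Choose an exact sequence of graded modules
$$0\longrightarrow\cK\longrightarrow\cE_{r}\longrightarrow\cdots
\longrightarrow\cE_0\longrightarrow\cG\longrightarrow0$$
in which each $\cE_l$ is a finite direct sum of shifts of modules
$\cO_Z(-a)[u_1,\dotsc,u_b]$. Only finitely many integers $a$ occur, and
every graded piece of every $\cE_l$ is a direct sum of the corresponding
sheaves $\cO_Z(-a)$. By Theorem~\ref{fujita} there is $d_0\ge0$ such that
these pieces have no higher cohomology after tensoring with $L(d')$, for
$d'\ge d_0$ and $L$ nef. The group in $(*)$ is then isomorphic to
$H^{r+2}(Z,\cK_j(d')\otimes L)$. This vanishes because $Z$ is covered by
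$r+1$ affine open sets.

Now fix $c$ such that $\cI(c)$ is generated by global sections
$u_1,\dotsc,u_b$. Apply $(*)$ to $\bigoplus_j(\cI^j/\cI^{j+1})(cj)$ on $Y$
and to $\bigoplus_j\cI^j(cj)$ on $\PP^r_A$, with a common $d_0$. If
$d\ge c+d_0$ and $j\ge1$, then $d'=(d-c)j\ge d_0$, and the lemma follows.
\end{proof}

\begin{Prop}\label{section}
Let $Y$ be a nonempty closed subscheme of $\PP^r_A$ and $L$ a nef line
bundle on $Y$. There are integers $d,m\ge1$ and an effective Cartier divisor
$\Gamma$ on $Y'=Y\times\PP^m$ with the following properties, where $\cJ$
denotes the ideal sheaf of $\Gamma$ in $\PP=\PP^r\times\PP^m$.
\begin{enumerate}
\item $\Gamma$ is a $\PP^{m-1}$-bundle over $Y$, and
$\cO_{Y'}(d,1)(-\Gamma)$ is the pullback of $L$.
\item For every $n\ge1$, the restriction map
$$H^0\big(\PP,\cJ^n(dn,n)\big)\longrightarrow
H^0\big(Y',\cO_{Y'}(dn,n)(-n\Gamma)\big)\cong H^0(Y,L^n)$$
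is surjective.
\item If $\pi:\widetilde\PP\to\PP$ is the blowup of $\cJ$, then
$\widetilde L=\cJ\cO_{\widetilde\PP}\otimes\pi^*\cO(d,1)$ is nef.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\cI$ be the ideal sheaf of $Y$. Take $d$ as in Lemma~\ref{vanishing}
and so large that $\cI(d)$ and $L^{-1}(d)$ are globally generated. Let
$\sigma_0,\dotsc,\sigma_m$ generate $L^{-1}(d)$, with $m\ge1$, and let
$T_0,\dotsc,T_m$ be the coordinates on $\PP^m$. We define $\Gamma$ to be the
zero scheme of
$$\sigma=T_0\sigma_0+\cdots+T_m\sigma_m\in
H^0\big(Y',L^{-1}(d)\boxtimes\cO(1)\big).$$

Over a small affine open set $\Spec(O)$ of $Y$ and a standard chart of
$\PP^m$, the section $\sigma$ is a polynomial whose coefficients generate
the unit ideal of $O$. Such a polynomial lies in no prime extended from $O$,
so it is a nonzerodivisor on every module extended from $O$. In particular
$\Gamma$ is a Cartier divisor. It is the projective bundle of lines in the
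kernel of $\cO_Y^{m+1}\to L^{-1}(d)$, and (1) follows.

(2) Let $\cI'=\cI\cO_\PP$ be the ideal sheaf of $Y'$. Locally
$\cJ=\cI'+(t)$, where $t$ lifts $\sigma$. As $\PP\to\PP^r$ is flat,
$\cI'^j/\cI'^{j+1}$ is the pullback of $\cI^j/\cI^{j+1}$, so $t$ is a
nonzerodivisor on it. Lemma~\ref{filtration} therefore gives
$$\cI'^j\cJ^{n-j}/\cI'^{j+1}\cJ^{n-j-1}\cong
(\cI'^j/\cI'^{j+1})\otimes\cO_{Y'}(-(n-j)\Gamma)\quad\text{for }0\le j<n.$$
By (1), the twist of this sheaf by $\cO(dn,n)$ is
$$\big((\cI^j/\cI^{j+1})(dj)\otimes L^{n-j}\big)\boxtimes\cO_{\PP^m}(j).$$
The last term of the filtration, twisted in the same way, is
$\cI^n(dn)\boxtimes\cO_{\PP^m}(n)$.

For $j\ge0$ the sheaf $\cO_{\PP^m}(j)$ has a free module of sections and no
higher cohomology. Hence, by Lemma~\ref{vanishing}, $H^1$ vanishes for the
factors with $j\ge1$ and for the last term. It follows that
$H^1(\PP,\cI'\cJ^{n-1}(dn,n))=0$. So every section of the factor with $j=0$
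lifts to $\cJ^n(dn,n)$, which is (2).

(3) Let $C$ be an integral curve in the closed fiber of $\widetilde\PP$. The
line bundle $\widetilde L|_C$ is a quotient of the pullback of $\cJ(d,1)$.
If some global section of $\cI'(d,1)$ has nonzero image in
$\widetilde L|_C$, then $\deg\widetilde L|_C\ge0$. Otherwise, since
$\cI'(d,1)$ is globally generated, $\widetilde L|_C$ is a quotient of the
pullback of $(\cJ/\cI')(d,1)=\cO_{Y'}(d,1)(-\Gamma)$. In that case
$C\to\PP$ factors through $Y'$, and $\widetilde L|_C$ is the pullback of
$L$. Its degree is again nonnegative.
\end{proof}

\begin{Thm}\label{transfer}
Let $A$ be a local domain, $Y$ a nonempty projective $A$-scheme and $L$ a
nef line bundle on $Y$.

Then there are a standard graded polynomial ring $S$ over $A$, a homogeneous
prime ideal $P$ of $S$ and an integer $\delta\ge1$ such that, for all
$n\gg0$, the $A$-module $H^0(Y,L^n)$ is a quotient of $[P^{(n)}]_{\delta n}$.
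\end{Thm}

\begin{proof}
We apply Proposition~\ref{section} twice. The first application gives a
scheme $\widetilde\PP$ that is projective over $A$ and integral, being the
blowup of a nonzero ideal on an integral scheme. For $n\gg0$ we have
$\pi_*(\cJ^n\cO_{\widetilde\PP})=\cJ^n$. Thus
$H^0(\widetilde\PP,\widetilde L^n)=H^0(\PP,\cJ^n(dn,n))$, which maps onto
$H^0(Y,L^n)$. Since $\widetilde L$ is nef, we may replace $(Y,L)$ by
$(\widetilde\PP,\widetilde L)$ and assume that $Y$ is integral.

Apply the proposition again. This time $\Gamma$ is integral by (1); let
$\gamma$ be its generic point. Let $S=A[X_0,\dotsc,X_r,T_0,\dotsc,T_m]$ be
the bihomogeneous coordinate ring of $\PP$, and let $P\subseteq S$ be the
bihomogeneous prime ideal of $\Gamma$. The map $\cO_{\PP,\gamma}\to S_P$ is
faithfully flat and $\cJ_\gamma S_P=PS_P$. So a form of bidegree $(dn,n)$
lies in $P^{(n)}$ exactly when its germ at $\gamma$ lies in
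$\cJ^n(dn,n)_\gamma$. In particular,
\[
H^0\big(\PP,\cJ^n(dn,n)\big)\subseteq[P^{(n)}]_{(dn,n)}.\tag{$\dagger$}
\]

The sheaf $\cO_{Y'}/\cO_{Y'}(-n\Gamma)$ has a filtration whose factors are
line bundles on $\Gamma$, so $\gamma$ is its only associated point.
Consequently every element of $[P^{(n)}]_{(dn,n)}$ restricts on $Y'$ to a
section of $\cO_{Y'}(dn,n)(-n\Gamma)$. This defines an $A$-linear map
$[P^{(n)}]_{(dn,n)}\to H^0(Y,L^n)$, which is onto by $(\dagger)$ and
Proposition~\ref{section}~(2). Finally, $[P^{(n)}]_{(dn,n)}$ is a direct
summand of the part of $P^{(n)}$ of total degree $(d+1)n$, so we can take
$\delta=d+1$.
\end{proof}

\begin{Rem}
The scheme $Y$ in Theorem~\ref{transfer} need not be reduced, irreducible or
flat over $A$. The one used in the next section is not reduced.
\end{Rem}

\section{Complete regular local rings}

In this section $(A,\fm,k)$ is a complete regular local ring of dimension
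four, of any characteristic, with regular system of parameters $x,y,z,w$.
Let $U,V,W$ be the coordinates on $\PP^2_A$. For a nonempty subset $\Sigma$
of $\{U,V,W\}$, we write $A[\Sigma]_n$ for the module of forms of degree $n$
that involve only the variables in $\Sigma$.

We first show that linear systems with separated variables can be realized
by nef line bundles.

\begin{Lma}\label{separated}
Let $\Sigma_1,\dotsc,\Sigma_a$ be nonempty subsets of $\{U,V,W\}$. For
$j=1,\dotsc,b$, let $Z_j$ be a closed subscheme of $\PP^2_A$ and let
$g_{j1},\dotsc,g_{ja}\in A[U,V,W]$ be forms of a common degree $d_j$. Put
$$M_n=\Big\{(H_i)\in\bigoplus_{i=1}^aA[\Sigma_i]_n:
\sum_ig_{ji}H_i\text{ vanishes on $Z_j$ for all $j$}\Big\}.$$

Then there are a nonempty projective $A$-scheme $Y$ and a nef line bundle
$L$ on $Y$ such that $M_n$ is a direct summand of $H^0(Y,L^n)$ for all
$n\ge0$.
\end{Lma}

\begin{proof}
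The group $1+\fm$ is uncountable, so it contains an element $u$ that is not
a root of unity. Let $D$ be the nodal cubic over $A$ obtained from $\PP^1_A$
by identifying the sections $0$ and $\infty$, and let $o$ be the image of
the section $1$. Gluing the trivial bundle by means of $u$ gives a line
bundle $\cN$ on $D$. It has degree zero on the fibers and is trivialized
along $o$. We have $H^0(D,\cN^l)=\{c\in A:c=u^lc\}$, which is $A$ for $l=0$
and $0$ for $l>0$.

Index the three factors of $D^3$ by $U,V,W$, and let $\cN_U,\cN_V,\cN_W$ be
the pullbacks of $\cN$ from these factors. Put
$$Y_0=\operatorname{Proj}_{D^3}\Sym(\cN_U\oplus\cN_V\oplus\cN_W),\qquad
L_0=\cO_{Y_0}(1).$$
On an integral curve in the closed fiber of $Y_0$, the pullback of one of
the three summands maps nontrivially to $L_0$. This pullback has degree
zero, so $L_0$ is nef. We identify the fiber of $Y_0$ over $(o,o,o)$ with
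$\PP^2_A$.

Let $D_\Sigma\subseteq D^3$ be the subscheme on which the coordinates
indexed by $\Sigma$ equal $o$, and let $Y_\Sigma\subseteq Y_0$ be its
preimage. Then
$$H^0(Y_\Sigma,L_0^n)=\bigoplus_{l_U+l_V+l_W=n}
H^0\big(D_\Sigma,\cN_U^{l_U}\otimes\cN_V^{l_V}\otimes\cN_W^{l_W}\big).$$
A summand equals $A$ if the exponents indexed outside $\Sigma$ are all zero.
Otherwise it vanishes: it is torsion-free over $A$, and it is zero over the
fraction field by the K\"unneth formula. Hence restriction to $\PP^2_A$
identifies $H^0(Y_\Sigma,L_0^n)$ with $A[\Sigma]_n$.

Let $\cK$ be the kernel of the map of coherent $\cO_{Y_0}$-modules
$$\bigoplus_i\cO_{Y_{\Sigma_i}}\longrightarrow\bigoplus_i\cO_{\PP^2_A}
\xrightarrow{\ (g_{ji})\ }\bigoplus_j\cO_{Z_j}(d_j).$$
Taking sections is left exact, so $H^0(Y_0,\cK\otimes L_0^n)=M_n$. Now let
$Y=\Spec_{Y_0}(\cO_{Y_0}\oplus\cK)$, with $\cK$ an ideal of square zero, and
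let $L$ be the pullback of $L_0$. Then $Y$ is finite over $Y_0$, the bundle
$L$ is nef, and $H^0(Y,L^n)=H^0(Y_0,L_0^n)\oplus M_n$.
\end{proof}

Next we write down a system of this kind that reads the binary digits of
$n$. For $n=\sum_l\varepsilon_l2^l$ with $\varepsilon_l\in\{0,1\}$, and for
$s\in\fm$, put
$$b_n(s)=\sum_l\varepsilon_ls^l\in A.$$

\begin{Lma}\label{binary}
Let $n\ge0$, $s\in\fm$ and $c\in A$. There is a unique pair of polynomials
$f_0,f_1\in A[t]$ of degree at most $n$ such that
$$f_0(t^2)+tf_1(t^2)-s\big(f_0(t)+f_1(t)\big)=ct^n.$$
It satisfies $f_1(1)=c\,b_n(s)$.
\end{Lma}

\begin{proof}
The pairs $(f_0,f_1)$ correspond bijectively to the polynomials
$f=f_0(t^2)+tf_1(t^2)$ of degree at most $2n+1$. Let $\Lambda$ be the
$A$-linear operator on these polynomials with
$\Lambda(t^j)=t^{\lfloor j/2\rfloor}$. Then $\Lambda f=f_0+f_1$, and the
equation reads $(1-s\Lambda)f=ct^n$. As $s\in\fm$ and $A$ is complete, its
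only solution is
$$f=c\sum_{l\ge0}s^l\,t^{\lfloor n/2^l\rfloor}.$$
Now $f_1(1)$ is the sum of the coefficients of the odd powers of $t$ in $f$,
and $\lfloor n/2^l\rfloor$ is odd exactly when $\varepsilon_l=1$.
\end{proof}

\begin{Prop}\label{nef}
For every function $\psi:\NN\to\NN$ there are a nonempty projective
$A$-scheme $Y$ and a nef line bundle $L$ on $Y$ such that
$\mu_A(H^0(Y,L^n))\ge\psi(n)$ for infinitely many $n$.
\end{Prop}

\begin{proof}
Choose integers $0=h_1<h_2<\cdots$ recursively, so that
$$h_{i+1}\ge\psi(n_i),\quad\text{where } n_i=2^{h_1}+\cdots+2^{h_i}.$$
For $s\in\fm$ put $\xi(s)=\sum_{i\ge1}s^{h_i}\in A$. Then
\[
\xi(s)-b_{n_i}(s)=s^{h_{i+1}}\cdot(\text{a unit of }A).\tag{$*$}
\]

We apply Lemma~\ref{separated} with eight unknown forms, namely
$$F_{s,0},\,F_{s,1}\in A[V,W]_n,\qquad G_s\in A[U,W]_n,\qquad
C_s=c_sU^n\in A[U]_n$$
for $s\in\{x,y\}$. The conditions are the following.
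\begin{enumerate}
\item[(i)] For each $s$, the form $G_s-F_{s,0}-F_{s,1}$ vanishes on the line
$U=V$.
\item[(ii)] For each $s$, the form $WF_{s,0}+UF_{s,1}-sWG_s-WC_s$ vanishes
on the conic $VW=U^2$.
\item[(iii)] The form $\sum_{s\in\{x,y\}}\big(\xi(s)C_s-F_{s,1}\big)$
vanishes on the subscheme defined by the ideal $(U-W,\,V-W,\,xw-yz)$.
\end{enumerate}

Let us compute the module $M_n$ of solutions. Put
$f_{s,j}(t)=F_{s,j}(t,1)$ and $g_s(t)=G_s(t,1)$. Vanishing on the line and
on the conic can be tested on their dense open parts, which are parametrized
by $(t:t:1)$ and $(t:t^2:1)$. So (i) says that $g_s=f_{s,0}+f_{s,1}$, and
(ii) then becomes the equation of Lemma~\ref{binary} with $c=c_s$. Thus the
solutions of (i) and (ii) correspond bijectively to the pairs
$(c_x,c_y)\in A^2$, and $f_{s,1}(1)=c_sb_n(s)$. Taking (iii) into account,
we find that $M_n$ is isomorphic to the module of pairs $(c_x,c_y)$ with
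$$c_x\big(\xi(x)-b_n(x)\big)+c_y\big(\xi(y)-b_n(y)\big)\in(xw-yz).$$

Let $n=n_i$ and $h=h_{i+1}$, and put $B=A/(xw-yz)$. By $(*)$, sending
$(c_x,c_y)$ to the class of $c_y$ maps $M_n$ onto $(x^hB:_By^h)$.
Lemma~\ref{quadric} now gives
$$\mu_A\big(H^0(Y,L^{n_i})\big)\ge\mu_A(M_{n_i})>h_{i+1}\ge\psi(n_i)$$
for every $i$.
\end{proof}

\begin{Thm}\label{regular}
Let $A$ be a complete regular local ring of dimension four, and let
$\varphi:\NN\to\NN$ be any function.

Then there are an integer $N$ and a prime ideal $Q$ of
$R=A[[X_1,\dotsc,X_N]]$ such that $\mu(Q^{(n)})\ge\varphi(n)$ for infinitely
many $n$.
\end{Thm}

\begin{proof}
Let $(Y,L)$ be given by Proposition~\ref{nef} for $\psi(n)=2^n\varphi(n)$.
Let $S=A[X_1,\dotsc,X_N]$, $P$ and $\delta$ be given by
Theorem~\ref{transfer}. By Lemma~\ref{count}, there are infinitely many $n$
with
$$2^n\varphi(n)\le\mu_A\big([P^{(n)}]_{\delta n}\big)
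\le(\delta n+1)^N\dim_k(P^{(n)}\otimes_Sk).$$
Hence $\dim_k(P^{(n)}\otimes_Sk)\ge\varphi(n)$ for infinitely many $n$.

It remains to pass to the completion. Put $Q=PR$. The ring $R/Q$ is the
product of the graded pieces of the domain $S/P$. Looking at terms of lowest
degree, we see that it is a domain. So $Q$ is prime. Since $S\to R$ is flat
and $P$ is the only associated prime of $S/P^{(n)}$, the only associated
prime of $R/P^{(n)}R$ is $Q$. Moreover $P^{(n)}R_Q=Q^nR_Q$. Therefore
$Q^{(n)}=P^{(n)}R\cong P^{(n)}\otimes_SR$, and
$\mu(Q^{(n)})=\dim_k(P^{(n)}\otimes_Sk)$.
\end{proof}

Taking $\varphi(n)=2^n$, and for instance $A=k[[x,y,z,w]]$ or
$A=\ZZ_p[[x,y,z]]$, we get $s\ell(Q)=\infty$. So Question~\ref{q1} has a
negative answer for regular rings in equal characteristic zero, in prime
characteristic and in mixed characteristic. Intersections of ordinary powers
behave no better.

\begin{Cor}\label{intersection}
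For $R$ and $Q$ as in Theorem~\ref{regular}, there is $a\in R\setminus Q$
such that $\mu(Q^n\cap(a)^n)\ge\varphi(n)$ for infinitely many $n$.
\end{Cor}

\begin{proof}
We recall the standard argument that $Q^{(n)}=(Q^n:a^n)$ for a suitable $a$
(cf.~\cite{HC}). The $R/Q$-torsion of $\gr_Q(R)$ is a finitely generated
ideal, so some $a\notin Q$ kills it. For $j<n$, an element of
$Q^{(n)}\cap Q^j$ has torsion image in $Q^j/Q^{j+1}$, so its product with
$a$ lies in $Q^{j+1}$. Hence $a^nQ^{(n)}\subseteq Q^n$. It follows that
$Q^n\cap(a)^n=a^nQ^{(n)}\cong Q^{(n)}$.
\end{proof}

\begin{Rem}
No such examples exist in rings essentially of finite type over a field.
There the formula $Q^{(n)}=(Q^n:a^n)$ computes $Q^{(n)}$ by elimination from
polynomials of degree $O(n)$ in a fixed number of variables. The degree bound
for Gr\"obner bases in~\cite{Db} then bounds $\mu(Q^{(n)})$ by a polynomial
in $n$.
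\end{Rem}

\begin{Rem}
In our proof the number $N$ is allowed to depend on $\varphi$. We have not
determined the least dimension of a regular local ring in which the symbolic
analytic spread can be infinite.
\end{Rem}

\section{Normal domains of prime characteristic}

In this section $k$ is an algebraically closed field of characteristic
$p>0$, and $B=k[[x,y,z,w]]/(xw-yz)$. This is a normal Gorenstein domain of
dimension three; let $\fn$ be its maximal ideal. For a normal domain $R$
with canonical module $\omega_R$, we write
$\omega_R^{(-n)}=\Hom_R(\omega_R^{\otimes n},R)$. If $R$ is complete local of
characteristic $p$, a theorem of Katzman, Schwede, Singh and Zhang
\cite[Theorem~3.3]{KSSZ} gives isomorphisms of left $R$-modules
\begin{equation}\label{kssz}
\cF^e(E)\cong\omega_R^{(1-q)}\quad\text{for all } e\ge0.
\end{equation}

To obtain a normal ring, we replace the scheme of the previous section by a
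smooth curve over $B$. The role of the series $\xi$ is played by a $p$-adic
integer.

Fix a smooth projective ordinary curve $C$ of genus two over $k$. Such
curves exist in every characteristic, as the generic curve is
ordinary~\cite{Ko}. Let $\omega$ denote the canonical bundle of $C$ and also
its base changes. The formal group of the Jacobian of $C$ is isomorphic to
$\widehat{\mathbb G}_m^2$ (see \cite[Section~2]{Ka}). In other words, the
completed local ring of the Jacobian at the origin is $O=k[[t_1,t_2]]$, and
the group law is multiplication in the coordinates $1+t_1$ and $1+t_2$. Let
$\cP$ be the Poincar\'e bundle on $C_O=C\times_k\Spec(O)$.

For $\beta\in\ZZ_p$, let $\cN_\beta$ be the line bundle on $C_B$ obtained
from $\cP$ by base change along
$$O\longrightarrow B,\qquad t_1\mapsto(1+x)^\beta-1,\quad
t_2\mapsto(1+y)^\beta-1.$$
These bundles are trivial on the closed fiber, and
$\cN_\beta\otimes\cN_{\beta'}\cong\cN_{\beta+\beta'}$.

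\begin{Lma}\label{curve}
If $\beta\in\ZZ_p$ is nonzero of $p$-adic valuation $v$, then
$$\mu_B\big(H^0(C_B,\omega\otimes\cN_\beta)\big)>p^v.$$
\end{Lma}

\begin{proof}
There is a minimal complex of free $O$-modules that computes the cohomology
of $\omega\otimes\cP$ after every base change. Since $h^0(C,\omega)=2$ and
$h^1(C,\omega)=1$, it has the form $O^2\to O$. Let
$\fa\subseteq(t_1,t_2)$ be the ideal generated by its two entries.

By duality, the transposed complex $O\to O^2$ computes the cohomology of
$\cP^{-1}$ after every base change. Its differential vanishes over $O/\fa$,
so the section $1$ on the closed fiber lifts to a section of $\cP^{-1}$ on
$C_{O/\fa}$. The zero locus of this section is proper over $O/\fa$ and misses
the closed fiber, so it is empty. Hence $\cP$ is trivial on $C_{O/\fa}$.
This means that $\Spec(O/\fa)$ maps to the origin of the Jacobian, that is,
$\fa=(t_1,t_2)$. After a change of basis in $O^2$, we may take the two
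entries to be $t_1$ and $t_2$.

Put $h=p^v$. The images of $t_1$ and $t_2$ in $B$ are unit multiples of
$x^h$ and $y^h$. So $H^0(C_B,\omega\otimes\cN_\beta)$ is isomorphic to the
kernel of $(x^h,y^h):B^2\to B$. This kernel maps onto $(x^hB:_By^h)$, and
Lemma~\ref{quadric} applies.
\end{proof}

\begin{Lma}\label{cone}
For every $\alpha\in\ZZ_p\setminus\ZZ$ there are a complete normal local
domain $R$ of dimension seven, containing its residue field $k$, and an
integer $N$ such that
$$\mu\big(\omega_R^{(-n)}\big)\ge\frac{p^{\,v_p(\alpha-j)}}{(4n+2)^N}
\quad\text{for all integers } 0\le j\le n.$$
\end{Lma}

\begin{proof}
Consider the line bundles $L_1=\omega$, $L_2=\omega\otimes\cN_1$ and
$L_3=\omega\otimes\cN_\alpha$ on $C_B$, and put $\cE=L_1\oplus L_2\oplus L_3$.
Let
$$\rho:X=\Spec_{C_B}\Sym(\cE)\longrightarrow C_B,\qquad
G=H^0(X,\cO_X)=\bigoplus_{l\ge0}H^0(C_B,\Sym^l\cE).$$
The scheme $X$ is smooth over $B$, with geometrically integral fibers of
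dimension four. So it is normal and integral, and $G$ is a normal graded
domain with $G_0=B$.

The bundle $\cO(1)$ on $\operatorname{Proj}_{C_B}\Sym(\cE)$ is ample,
because its restriction to the closed fiber $C\times\PP^2$ is
$\omega\boxtimes\cO(1)$. Since $G$ is its section ring, $G$ is generated
over $B$ by finitely many, say $N$, homogeneous elements of positive degree.
Let $R$ be the completion of $G$ at $\fn+G_+$. As $G$ is excellent, $R$ is a
normal local domain. Its dimension is $3+4=7$.

Let $X^\circ$ be the complement of the zero section in $X$. Both $X^\circ$
and $\Spec(G)\setminus V(G_+)$ are the $\mathbb G_m$-bundle associated with
$\cO(1)$, so they are isomorphic. The complement of $X^\circ$ has
codimension three in $X$ and four in $\Spec(G)$. Since $B$ is Gorenstein and
$X^\circ$ is smooth over $B$, the canonical module of $G$ restricts on
$X^\circ$ to
$$\textstyle\bigwedge^4\Omega_{X/B}=\rho^*(\omega\otimes\det\cE)
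=\rho^*(\omega^4\otimes\cN_{1+\alpha}).$$
Sections of a reflexive sheaf on a normal scheme extend across closed sets
of codimension at least two. Applying this on $\Spec(G)$ and on $X$, we get
\begin{align*}
\omega_G^{(-n)}&\cong H^0\big(X,\rho^*(\omega^4\otimes\cN_{1+\alpha})^{-n}\big)\\
&=\bigoplus_{l_1,l_2,l_3\ge0}H^0\big(C_B,\,
\omega^{l_1+l_2+l_3-4n}\otimes\cN_{(l_2-n)+(l_3-n)\alpha}\big).
\end{align*}
Grade this module by $l_1+l_2+l_3$. For $0\le j\le n$, the summand with
$(l_1,l_2,l_3)=(2n+j,\,n-j,\,n+1)$ has degree $4n+1$ and equals
$H^0(C_B,\omega\otimes\cN_{\alpha-j})$. Since
$\omega_R^{(-n)}\cong\omega_G^{(-n)}\otimes_GR$, the inequality follows from
Lemmas~\ref{count} and~\ref{curve}.
\end{proof}

\begin{Thm}\label{normal}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$\varphi:\NN\to\NN$ be any function.

Then there is a complete normal local domain $R$ of dimension seven,
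containing its residue field $k$, such that $c_e(R)\ge\varphi(e)$ for
infinitely many $e$. In particular, there is such a ring with
$\cx_F(R)=\infty$.
\end{Thm}

\begin{proof}
We may assume that $\varphi$ is positive and nondecreasing. Put
$\psi(e)=(e\varphi(e))^e$. Choose integers $1=e_1<e_2<\cdots$ recursively,
so that
$$p^{e_{i+1}-1}\ge2^{e_i^2}\psi(e_i).$$
Let $\alpha=\sum_{i\ge1}p^{e_i-1}\in\ZZ_p$, and let $j_i$ be the sum of its
first $i$ terms. The $p$-adic expansion of $\alpha$ has infinitely many
nonzero digits and infinitely many zero digits, so $\alpha\notin\ZZ$.
Moreover,
$$j_i\le p^{e_i}-1\quad\text{and}\quad v_p(\alpha-j_i)=e_{i+1}-1.$$
Let $R$ and $N$ be given by Lemma~\ref{cone}. Taking $n=p^{e_i}-1$ and
$j=j_i$, and using \eqref{kssz}, we obtain
\[
\mu\big(\cF^{e_i}(E)\big)\ge\frac{2^{e_i^2}\psi(e_i)}{(4p^{e_i})^N}
\ge\psi(e_i)\quad\text{for all } i\gg0.\tag{$\ddagger$}
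\]

Suppose that $c_e(R)<\varphi(e)$ for all large $e$. Then there is $K\ge1$
with $c_e(R)\le K\varphi(e)$ for all $e\ge1$. For each $e\ge1$, choose
$c_e(R)$ operators that generate $\cF^e(E)$ modulo the products of operators
of smaller positive degrees. We have $\theta\circ r=r^q\theta$ for
$\theta\in\cF^e(E)$ and $r\in R$. By induction, the left $R$-module
$\cF^e(E)$ is therefore generated by the products of chosen operators of
total degree $e$. There are $2^{e-1}$ ways to write $e$ as an ordered sum of
positive integers, and each accounts for at most $(K\varphi(e))^e$ products.
Hence
$$\mu\big(\cF^e(E)\big)\le(2K\varphi(e))^e<\psi(e)\quad\text{for } e>2K,$$
which contradicts $(\ddagger)$.

For the last assertion, take $\varphi(e)=p^{e^2}$.
\end{proof}

This answers Question~\ref{q2} in the negative.

\begin{Rem}
Write the ring of Theorem~\ref{normal} as $R=S/I$, with $(S,\fm)$ a power
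series ring. Then $\cF^e(E)\cong(I^{[q]}:I)/I^{[q]}$; see \cite{F, KSSZ}. The
ideal $(I^{[q]}:I)$ is the one through which the Frobenius splitting numbers
are computed in \cite[Proposition~3.1]{EY}. Its image in $S/\fm^{[q]}$ has
length at most $q^{\dim(S)}$, while by $(\ddagger)$ its number of generators
is not bounded by any power of $q$.
\end{Rem}

\begin{Rem}
Theorem~\ref{normal} makes no assertion about strongly F-regular rings, and
our construction does not decide Question~\ref{q2} for them.
\end{Rem}

\begin{thebibliography}{KSSZ}

\bibitem[B]{B} J.~Becker, \emph{A counterexample to Artin approximation with
respect to subrings}, Math. Ann. \textbf{230} (1977), 195--196.

\bibitem[CS]{CS} S.~D.~Cutkosky and V.~Srinivas, \emph{On a problem of
Zariski on dimensions of linear systems}, Ann. of Math. (2) \textbf{137}
(1993), 531--559.

\bibitem[DM]{DM} H.~Dao and J.~Monta\~no, \emph{Symbolic analytic spread:
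upper bounds and applications}, J. Inst. Math. Jussieu \textbf{20} (2021),
1969--1981.

\bibitem[Db]{Db} T.~W.~Dub\'e, \emph{The structure of polynomial ideals and
Gr\"obner bases}, SIAM J. Comput. \textbf{19} (1990), 750--773.

\bibitem[Du]{Du} S.~P.~Dutta, \emph{Symbolic powers, intersection
multiplicity, and asymptotic behaviour of Tor}, J. London Math. Soc. (2)
\textbf{28} (1983), 261--281.

\bibitem[EP]{EP} F.~Enescu and F.~P\'erez, \emph{The Frobenius exponent of
Cartier subalgebras}, J. Pure Appl. Algebra \textbf{224} (2020).

\bibitem[EY1]{EY} F.~Enescu and Y.~Yao, \emph{The lower semicontinuity of
the Frobenius splitting numbers}, Math. Proc. Cambridge Philos. Soc.
\textbf{150} (2011), 35--46.

\bibitem[EY2]{EY2} F.~Enescu and Y.~Yao, \emph{The Frobenius complexity of a
local ring of prime characteristic}, J. Algebra \textbf{459} (2016),
133--156.

\bibitem[F]{F} R.~Fedder, \emph{F-purity and rational singularity}, Trans.
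Amer. Math. Soc. \textbf{278} (1983), 461--480.

\bibitem[HC]{HC} M.~Hochster and Y.~Chen, \emph{Filtration theorems, Hilbert
functions, and generic freeness}, preprint (2026), arXiv:2610.41200.

\bibitem[Ka]{Ka} N.~M.~Katz, \emph{Serre--Tate local moduli}, Surfaces
alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981,
138--202.

\bibitem[KSSZ]{KSSZ} M.~Katzman, K.~Schwede, A.~K.~Singh and W.~Zhang,
\emph{Rings of Frobenius operators}, Math. Proc. Cambridge Philos. Soc.
\textbf{157} (2014), 151--167.

\bibitem[Ke]{Ke} D.~S.~Keeler, \emph{Ample filters of invertible sheaves},
J. Algebra \textbf{259} (2003), 243--283; corrigendum, J. Algebra
\textbf{507} (2018).

\bibitem[Ko]{Ko} N.~Koblitz, \emph{$p$-adic variation of the zeta-function
over families of varieties defined over finite fields}, Compositio Math.
\textbf{31} (1975), 119--218.

\bibitem[Reg]{Reg} \emph{The regularity function of symbolic powers of
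homogeneous ideals}, preprint (2026), arXiv:2612.09107.

\bibitem[ST]{ST} A.~Sannai and H.~Tanaka, \emph{Infinitely generated
symbolic Rees algebras over finite fields}, Algebra Number Theory
\textbf{13} (2019), 1879--1891.

\bibitem[Z]{Z} O.~Zariski, \emph{The theorem of Riemann--Roch for high
multiples of an effective divisor on an algebraic surface}, Ann. of Math.
(2) \textbf{76} (1962), 560--615.

\end{thebibliography}

\end{document}
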